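\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Db}{\mathrm{D^b}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm m}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cor}{Cor}
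\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\str}{str}

\begin{document}

\title{The Chern number $c_1c_{n-1}$ is a derived invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that derived equivalent smooth complex projective varieties of any dimension $n$ have the same Chern number $c_1c_{n-1}$.
It follows that their Poincar\'e polynomials are congruent modulo $(1+t)^4$, as predicted by the conjecture that Hodge numbers are derived invariants.
In dimension six we deduce that $b_3-2b_2$ is a derived invariant, and that the conjecture holds for all varieties without odd cohomology.
The proof rests on a trace formula for algebraic cycles acting on Hodge cohomology twisted by powers of the canonical bundle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A conjecture attributed to Kontsevich predicts that smooth complex projective varieties $X$ and $Y$ with equivalent bounded derived categories have the same Hodge numbers.
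Besides the Euler characteristic $c_n$, the Hodge numbers of an $n$-dimensional variety determine the Chern number $c_1c_{n-1}$, through the identity of Libgober and Wood \cite{LW}:
\begin{equation}
\label{eq:LW}
\sum_{p,q} (-1)^{p+q} \Big(p - \frac n2\Big)^2 h^{p,q}(X)
= \frac{n}{12} \int_X c_n(X) + \frac16 \int_X c_1(X)\, c_{n-1}(X).
\end{equation}
The conjecture therefore predicts that $c_1c_{n-1}$ is a derived invariant.
In this paper we prove this prediction in every dimension, with no hypothesis on the varieties.
We do not prove the full conjecture; its cases which follow from our theorem are discussed in \S\ref{ss:intro-applications}.

\subsection{Background}

An equivalence $\Db(X) \simeq \Db(Y)$ induces an isomorphism on cohomology which preserves the difference $p-q$, but not the degree $p+q$.
Thus the sums $\sum_{p-q=k} h^{p,q}$ are derived invariants, and the difficulty is to see how each of them is distributed among the degrees.

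Popa and Schnell \cite{PS} proved the invariance of $h^{0,1}$, and Abuaf \cite{Abuaf-forms} recently proved that of $h^{0,2}$.
Antieau used the signature to complete the proof of the conjecture for fourfolds (see the introduction of \cite{Abuaf-forms}), and Abuaf \cite{Abuaf-signature} refined this argument to each value of $p-q$.
The conjecture is also known for special classes, such as hyperk\"ahler varieties \cite{Taelman} and, more generally, holomorphic symplectic varieties \cite{Abuaf-forms}.
The analogous statement in positive characteristic is false \cite{AB}.

For arbitrary varieties, the results above control the first Betti number and the sums of the even and of the odd Betti numbers.
We will add to this list a relation which involves all of the cohomological degrees.

\subsection{The main theorem}

Our result applies to any pair of line bundles intertwined by an equivalence.

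\begin{theorem}
\label{thm:main}
Let $X$ and $Y$ be smooth complex projective varieties of dimension $n \geq 1$, and let $\Phi \colon \Db(X) \to \Db(Y)$ be an equivalence.
Let $L$ and $M$ be line bundles on $X$ and $Y$ for which there is an isomorphism of functors $\Phi(- \otimes L) \cong \Phi(-) \otimes M$.
Then
\begin{equation*}
\int_X c_1(L)\, c_{n-1}(X) = \int_Y c_1(M)\, c_{n-1}(Y).
\end{equation*}
\end{theorem}

Since equivalences commute with Serre functors, the hypothesis always holds for $L = \omega_X$ and $M = \omega_Y$.
To state the consequences, write
\begin{equation*}
P_X(t) = \sum_i b_i(X)\, t^i
\qquad \text{and} \qquad
\chi_y(X) = \sum_p \chi(X, \Omega^p_X)\, y^p .
\end{equation*}

\begin{theorem}
\label{thm:betti}
Let $X$ and $Y$ be derived equivalent smooth complex projective varieties of dimension $n \geq 1$. Then
\begin{equation*}
\int_X c_1(X)\, c_{n-1}(X) = \int_Y c_1(Y)\, c_{n-1}(Y).
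\end{equation*}
Moreover, there are congruences
\begin{equation*}
P_X(t) \equiv P_Y(t) \pmod{(1+t)^4}
\qquad \text{and} \qquad
\chi_y(X) \equiv \chi_y(Y) \pmod{(1+y)^4}.
\end{equation*}
In particular, $\sum_i (-1)^i i^2 b_i$ is a derived invariant.
\end{theorem}

\subsection{Applications}
\label{ss:intro-applications}

Together with the results recalled above, Theorem~\ref{thm:betti} has the following consequences in dimensions six to eight.

\begin{corollary}
\label{cor:six}
Let $X$ and $Y$ be derived equivalent smooth complex projective sixfolds.
\begin{enumerate}
\item We have $b_3(X) - 2b_2(X) = b_3(Y) - 2b_2(Y)$.
\item If $b_2(X) = b_2(Y)$, then all Betti numbers of $X$ and $Y$ agree.
\item If $H^3(X,\bC)$ and $H^3(Y,\bC)$ have the same Hodge numbers, then all Hodge numbers of $X$ and $Y$ agree. This holds whenever $X$ has no odd rational cohomology.
\end{enumerate}
\end{corollary}

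\begin{corollary}
\label{cor:eight}
Let $X$ and $Y$ be derived equivalent smooth complex projective varieties of dimension $7$ or $8$, and assume $h^{p,q}(X) = 0$ for $p \neq q$.
Then $X$ and $Y$ have the same Hodge numbers if and only if they have the same Picard number.
\end{corollary}

\subsection{Marked correspondences}

Let us outline the proof of Theorem~\ref{thm:main}.
Consider the spaces
\begin{equation*}
H(X, L^m) = \bigoplus_{p,q} H^q(X, \Omega^p_X \otimes L^m), \qquad m \geq 1,
\end{equation*}
and the operator $\bp_X$ which multiplies the $(p,q)$ summand by $p$.
By Riemann--Roch, the supertrace of $\bp_X$ is an affine function of $m$ with slope $-\int_X c_1(L) c_{n-1}(X)$.

For $L = \omega_X$, Orlov \cite{Orlov-equivalences} showed that these spaces are derived invariants.
However, the operator $\bp_X$ is not preserved by equivalences.
To control the discrepancy, we construct isomorphisms $H(X,L^m) \cong H(Y,M^m)$ from algebraic cycles.
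The cycles live on the product of the $\Gm$-torsors of $L$ and $M$, and we call them \emph{marked correspondences}.
Under these isomorphisms, the difference $\bp_Y - \bp_X$ is itself the action of a marked correspondence.
The key point (Proposition~\ref{prop:trace}) is that the supertrace of a marked correspondence has the form $\sum_j a_j \lambda_j^m$ with constant coefficients $a_j$.
An affine function of this form has slope zero.

\begin{remark}
Splitting the Mukai vector of a kernel into homogeneous correspondences is an idea of Orlov \cite{Orlov-motives}.
Our passage to $\Gm$-torsors is analogous to the lifting of equivalences to canonical covers by Bridgeland and Maciocia \cite{BM}.
For the action of cycles on the Hodge cohomology of nonproper varieties we rely on the work of Chatzistamatiou and R\"ulling \cite{CR}.
\end{remark}

\subsection{Conventions}

Varieties are irreducible and quasi-projective over $\bC$, and coherent cohomology is taken in the Zariski topology.
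Equivalences are exact and $\bC$-linear.
Chow groups have rational coefficients, and $G_0$ denotes the Grothendieck group of coherent sheaves.
Functors applied to complexes are derived.
We often omit pullbacks of line bundles from the notation.
The supertrace $\str$ of an even operator is its trace on the even part minus its trace on the odd part.

\subsection{Organization of the paper}

In \S\ref{sec:prelim} we recall what we need about Hodge cohomology, correspondences, and kernels.
In \S\ref{sec:marked} we introduce marked correspondences and prove the trace formula.
In \S\ref{sec:proof} we prove Theorem~\ref{thm:main}.
In \S\ref{sec:applications} we deduce Theorem~\ref{thm:betti} and its corollaries.

\section{Preliminaries}
\label{sec:prelim}

This section collects known results.
In \S\ref{ss:hodge} we fix notation for twisted Hodge cohomology, in \S\ref{ss:corr} we review correspondences with proper support, and in \S\ref{ss:kernels} we recall the basic properties of Fourier--Mukai kernels.

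\subsection{Twisted Hodge cohomology}
\label{ss:hodge}

For a line bundle $L$ on a smooth variety $X$ we set
\begin{equation*}
H^{p,q}(X,L) = H^q(X, \Omega^p_X \otimes L), \qquad
H(X,L) = \bigoplus_{p,q} H^{p,q}(X,L), \qquad
H(X) = H(X,\cO_X).
\end{equation*}
The parity of $x \in H^{p,q}(X,L)$ is that of $|x| = p+q$, and the cup product is commutative in the graded sense.

A morphism $f \colon Z \to X$ of smooth varieties induces $f^* \colon H(X,L) \to H(Z,f^*L)$.
Suppose $f$ is proper, and set $r = \dim Z - \dim X$ and $\omega_f = \omega_Z \otimes f^*\omega_X^{-1}$.
Under the identification $\Omega^p_X \cong \wedge^{\dim X - p} T_X \otimes \omega_X$ and its analogue for $Z$, the exterior powers of $df$ give maps
\begin{equation}
\label{eq:df}
\Omega_Z^{p+r} \to f^*\Omega^p_X \otimes \omega_f .
\end{equation}
Combined with the Grothendieck trace $f_*\omega_f[r] \to \cO_X$, they define the pushforward
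\begin{equation*}
f_* \colon H^{p+r,q+r}(Z,f^*L) \to H^{p,q}(X,L).
\end{equation*}
We use the usual signs, for which the projection formula holds.

If $X$ is projective, we write $\int_X$ for pushforward to a point.
By Serre duality, $(x,y) \mapsto \int_X xy$ is a perfect pairing between $H(X,L)$ and $H(X,L^{-1})$, and for $f$ as above we have
\begin{equation}
\label{eq:adjoint}
\int_X f_*(x)\, y = \int_Z x\, f^*(y).
\end{equation}
Let $\bp_X$ be the operator which acts on $H^{p,q}(X,L)$ as multiplication by $p$.

\begin{lemma}
\label{lem:RR}
If $X$ is smooth and projective of dimension $n \geq 1$, then
\begin{equation*}
\str\big(\bp_X \mid H(X,L^m)\big) = \frac n2 \int_X c_n(X) - m \int_X c_1(L)\, c_{n-1}(X).
\end{equation*}
\end{lemma}

\begin{proof}
The left side equals $\sum_p (-1)^p p\, \chi(X, \Omega^p_X \otimes L^m)$.
If $x_1, \dots, x_n$ are the Chern roots of $T_X$, then
\begin{equation*}
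\sum_p (-z)^p \ch(\Omega^p_X) \td(X) = \prod_i x_i\, \frac{1 - z e^{-x_i}}{1 - e^{-x_i}} .
\end{equation*}
The derivative of the right side at $z=1$ is
\begin{equation*}
- \sum_i \frac{x_i}{e^{x_i}-1} \prod_{j \neq i} x_j = -c_{n-1}(X) + \frac n2\, c_n(X).
\end{equation*}
It remains to multiply by $\ch(L^m)$ and apply Hirzebruch--Riemann--Roch.
\end{proof}

\subsection{Correspondences with proper support}
\label{ss:corr}

For smooth varieties $U_1$ and $U_2$ we set
\begin{equation*}
\Cor(U_1,U_2) = \varinjlim_{W} \CH_*(W),
\end{equation*}
where $W$ runs over the closed subsets of $U_1 \times U_2$ which are proper over $U_2$.
A cycle of codimension $\dim U_1 + i$ in $U_1 \times U_2$ is said to have \emph{degree} $i$.
If $\gamma \in \Cor(U_1,U_2)$ and $\gamma' \in \Cor(U_2,U_3)$ are supported on $W$ and $W'$, their composition is
\begin{equation*}
\gamma' \circ \gamma = \pr_{13*}(\pr_{12}^*\gamma \cdot \pr_{23}^*\gamma').
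\end{equation*}
Here the product is the refined intersection product, a class on $W \times_{U_2} W'$.
This set is proper over $U_3$, so the pushforward is defined and lies in $\Cor(U_1,U_3)$.
We write $\Gamma_f$ for the graph of a morphism $f$, and ${}^t\Gamma_f$ for its transpose.

\begin{theorem}[{\cite[\S1.3 and Theorem~3.1.8]{CR}}]
\label{thm:CR}
Every $\gamma \in \Cor(U_1,U_2)$ induces a linear map $H(U_1) \to H(U_2)$.
This assignment is additive and compatible with composition.
For a morphism $f$ of smooth varieties, ${}^t\Gamma_f$ induces $f^*$; if $f$ is proper, $\Gamma_f$ induces $f_*$.
A correspondence of degree $i$ takes $H^{p,q}$ to $H^{p+i,q+i}$.
\end{theorem}

The result is proved in \cite{CR} over any perfect field.

Correspondences can be produced from sheaves as follows.
For $W$ and $W'$ as above and classes $\xi \in G_0(W)$ and $\xi' \in G_0(W')$, viewed as classes of perfect complexes with support, we have the convolution
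\begin{equation*}
\xi' * \xi = \pr_{13*}(\pr_{12}^*\xi \otimes \pr_{23}^*\xi') \in G_0\big(\pr_{13}(W \times_{U_2} W')\big).
\end{equation*}
Let $\ch(\xi) \in \CH_*(W)$ be the localized Chern character, and define
\begin{equation*}
v(\xi) = \ch(\xi) \cdot \pr_1^*\td(U_1) \in \Cor(U_1,U_2).
\end{equation*}

\begin{lemma}
\label{lem:mukai}
We have $v(\xi' * \xi) = v(\xi') \circ v(\xi)$.
If $g$ is an automorphism of a smooth variety, then $v(\cO_{\Gamma_g}) = \Gamma_g$.
\end{lemma}

\begin{proof}
Set $\eta = \pr_{12}^*\xi \otimes \pr_{23}^*\xi'$.
The localized Chern character is compatible with pullbacks and products (see \cite[\S18.1]{Fulton} and \cite[Chapter~11]{Roberts}), so $\ch(\eta) = \pr_{12}^*\ch(\xi) \cdot \pr_{23}^*\ch(\xi')$.
The morphism $\pr_{13}$ is proper on the support of $\eta$.
Hence the Riemann--Roch theorem for singular varieties \cite[Theorem~18.3]{Fulton} gives
\begin{equation*}
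\ch(\pr_{13*}\eta) = \pr_{13*}\big(\ch(\eta) \cdot \pr_2^*\td(U_2)\big).
\end{equation*}
Multiplying by $\pr_1^*\td(U_1)$ proves the first claim.
The same theorem gives $\ch(\cO_{\Gamma_g}) = \td(\Gamma_g)^{-1} \cap [\Gamma_g]$, since the normal bundle of $\Gamma_g$ is isomorphic to its tangent bundle.
This proves the second claim.
\end{proof}

\subsection{Fourier--Mukai kernels}
\label{ss:kernels}

We refer to \cite[Chapter~5]{Huybrechts} for the following facts.
An equivalence $\Phi \colon \Db(X) \to \Db(Y)$ between smooth projective varieties is given by a kernel $P \in \Db(X \times Y)$, unique up to isomorphism.
The varieties have the same dimension $n$, and $\Phi(- \otimes \omega_X) \cong \Phi(-) \otimes \omega_Y$.
The inverse of $\Phi$ has kernel $Q = P^\vee \otimes \omega_X[n]$, regarded as an object on $Y \times X$.
Thus
\begin{equation}
\label{eq:inverse}
Q * P \cong \cO_{\Delta_X} \qquad \text{and} \qquad P * Q \cong \cO_{\Delta_Y}.
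\end{equation}

\section{Marked correspondences}
\label{sec:marked}

In this section we let cycles act on twisted Hodge cohomology.
In \S\ref{ss:torsors} we embed the latter into the Hodge cohomology of a $\Gm$-torsor.
In \S\ref{ss:action} we single out a class of correspondences preserving the image, and in \S\ref{ss:trace} we compute their supertraces.

\subsection{Marked varieties}
\label{ss:torsors}

A \emph{marked variety} is a pair $(X,L)$ consisting of a smooth projective variety and a line bundle on it.
Its \emph{torsor} is
\begin{equation*}
\pi \colon X^\circ = \Spec_X \Big( \bigoplus_{m \in \bZ} L^m \Big) \to X,
\end{equation*}
where $\Gm$ acts on the summand $L^m$ with weight $m$.
A \emph{morphism} $f \colon (Z,N) \to (X,L)$ is a morphism $f \colon Z \to X$ together with an isomorphism $f^*L \cong N$.
Equivalently, it is a $\Gm$-equivariant morphism $f^\circ \colon Z^\circ \to X^\circ$.
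Note that $f^\circ$ is a base change of $f$, and so is proper.
Such a morphism induces maps $f^*$ and $f_*$ between $H(X,L^m)$ and $H(Z,N^m)$ for all $m$.

The inclusions $\Omega^p_X \otimes L^m \subset \pi_*\pi^*\Omega^p_X \subset \pi_*\Omega^p_{X^\circ}$ induce maps
\begin{equation}
\label{eq:embedding}
H(X,L^m) \to H(X^\circ).
\end{equation}

\begin{lemma}
\label{lem:embedding}
For $m \geq 1$ the map \eqref{eq:embedding} is injective.
For a morphism $f$ of marked varieties, the maps \eqref{eq:embedding} intertwine $f^*$ with $(f^{\circ})^*$, and $f_*$ with $(f^\circ)_*$.
\end{lemma}

\begin{proof}
Let $E$ be the vector field on $X^\circ$ which generates the $\Gm$-action, and let $\iota_E$ be contraction with $E$.
The subsheaf $\Omega^p_X \otimes L^m \subset \pi_*\Omega^p_{X^\circ}$ consists of the forms $\alpha$ of weight $m$ with $\iota_E\alpha = 0$.
For these forms Cartan's formula gives $\iota_E d\alpha = m\alpha$.
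Therefore projection to weight $m$, followed by $\frac1m \iota_E d$, is a retraction onto this subsheaf in the category of sheaves of vector spaces.
As $\pi$ is affine, injectivity follows.

Compatibility with pullback is clear.
For pushforward, identify forms with polyvectors as in \S\ref{ss:hodge}, using $E$ to identify $\omega_{X^\circ}$ with $\pi^*\omega_X$.
The inclusion $\pi^*\Omega^p_X \subset \Omega^p_{X^\circ}$ is then given by lifting a polyvector and multiplying it by $E$.
Since $df^\circ$ takes $E$ to $E$, these inclusions commute with the maps \eqref{eq:df}.
The claim follows because the Grothendieck trace commutes with the flat base change $\pi$.
\end{proof}

From now on we regard $H(X,L^m)$, for $m \geq 1$, as a subspace of $H(X^\circ)$.

\subsection{The action on twisted Hodge cohomology}
\label{ss:action}

Let $(X,L)$ and $(Y,M)$ be marked varieties.
The group $\Gm$ acts diagonally on $X^\circ \times Y^\circ$, which is a torsor over the quotient
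\begin{equation}
\label{eq:T}
T_{XY} = \Spec_{X \times Y}\Big( \bigoplus_{m \in \bZ} L^m \boxtimes M^{-m} \Big).
\end{equation}
Note that $X^\circ \times Y^\circ \cong T_{XY} \times_Y Y^\circ$.
So by descent, an invariant closed subset $W \subset X^\circ \times Y^\circ$ is proper over $Y^\circ$ if and only if $W/\Gm \subset T_{XY}$ is projective.

\begin{definition}
A \emph{marked correspondence} from $(X,L)$ to $(Y,M)$ is an element of $\Cor(X^\circ,Y^\circ)$ which comes from $\CH_*(W)$ for some $\Gm$-invariant closed subset $W \subset X^\circ \times Y^\circ$ proper over $Y^\circ$.
\end{definition}

Linear combinations, homogeneous components, and compositions of marked correspondences are marked.
For a morphism $f$ of marked varieties, $\Gamma_{f^\circ}$ and ${}^t\Gamma_{f^\circ}$ are marked.
These examples generate all others:

\begin{lemma}
\label{lem:generators}
Every marked correspondence from $(X,L)$ to $(Y,M)$ is a linear combination of classes of invariant subvarieties $W \subset X^\circ \times Y^\circ$ proper over $Y^\circ$.
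For each such $W$ there are morphisms of marked varieties
\begin{equation*}
(X,L) \xleftarrow{\ a\ } (Z,N) \xrightarrow{\ b\ } (Y,M)
\end{equation*}
such that $[W] = \Gamma_{b^\circ} \circ {}^t\Gamma_{a^\circ}$.
\end{lemma}

\begin{proof}
An invariant closed subset $W$ is the complement of the zero section in a line bundle over $W/\Gm$.
Hence the pullback $\CH_*(W/\Gm) \to \CH_{*+1}(W)$ is surjective, which proves the first claim.
If $W$ is irreducible, choose a projective resolution $Z \to W/\Gm$, and let $Z^\circ \to Z$ be the pullback of the torsor $W \to W/\Gm$.
The two projections define equivariant morphisms $a^\circ$ and $b^\circ$ out of $Z^\circ$.
Then $\Gamma_{b^\circ} \circ {}^t\Gamma_{a^\circ} = (a^\circ,b^\circ)_*[Z^\circ] = [W]$.
\end{proof}

\begin{proposition}
\label{prop:action}
For $m \geq 1$, the action of a marked correspondence $\gamma$ from $(X,L)$ to $(Y,M)$ restricts to an even linear map
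\begin{equation*}
\gamma^{(m)} \colon H(X,L^m) \to H(Y,M^m).
\end{equation*}
The assignment $\gamma \mapsto \gamma^{(m)}$ is linear and compatible with composition.
If $\gamma$ has degree $i$, then
\begin{equation}
\label{eq:commutator}
\bp_Y\, \gamma^{(m)} - \gamma^{(m)} \bp_X = i\, \gamma^{(m)}.
\end{equation}
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:CR} and Lemma~\ref{lem:embedding}, the action of $\Gamma_{b^\circ} \circ {}^t\Gamma_{a^\circ}$ restricts to the map $b_*a^*$ from $H(X,L^m)$ to $H(Y,M^m)$.
In view of Lemma~\ref{lem:generators}, this proves the first claim.
The others are inherited from Theorem~\ref{thm:CR}.
\end{proof}

\begin{example}
\label{ex:point}
Let $\pt$ denote the point with the trivial line bundle, so that $\pt^\circ = \Gm$ and each space $H(\pt,\cO^m)$ is $\bC$.
The invariant subvarieties of $\Gm \times \Gm$ which are proper over the second factor are the graphs of the scalar multiplications.
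Each of them acts on $H(\pt,\cO^m)$ by $\lambda^m$, for some $\lambda \in \bC^\times$ independent of $m$.
So by Lemma~\ref{lem:generators}, for any marked correspondence $\gamma$ from $\pt$ to $\pt$, the scalar $\gamma^{(m)}$ is a finite linear combination of functions $m \mapsto \lambda^m$.
\end{example}

\subsection{The trace formula}
\label{ss:trace}

We now show that supertraces on any marked variety behave as in Example~\ref{ex:point}.

\begin{proposition}
\label{prop:trace}
Let $\gamma$ be a marked correspondence from $(X,L)$ to itself.
Then there are finitely many $a_j \in \bQ$ and $\lambda_j \in \bC^\times$ such that
\begin{equation*}
\str\big(\gamma^{(m)} \mid H(X,L^m)\big) = \sum_j a_j \lambda_j^m \qquad \text{for all } m \geq 1.
\end{equation*}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:generators} we may assume $\gamma^{(m)} = b_*a^*$ for two morphisms $a,b \colon (Z,N) \to (X,L)$.
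The isomorphisms $a^*L \cong N \cong b^*L$ trivialize the pullback of $L \boxtimes L^{-1}$ along $\nu = (a,b)$.
Its pullback along the diagonal $\Delta$ is canonically trivial.
We thus have morphisms of marked varieties
\begin{equation*}
\pt \xleftarrow{\ \sigma\ } (X,\cO_X) \xrightarrow{\ \Delta\ } (X \times X, L \boxtimes L^{-1})
\xleftarrow{\ \nu\ } (Z,\cO_Z) \xrightarrow{\ \tau\ } \pt .
\end{equation*}
They define a marked correspondence
\begin{equation*}
\kappa = \Gamma_{\tau^\circ} \circ {}^t\Gamma_{\nu^\circ} \circ \Gamma_{\Delta^\circ} \circ {}^t\Gamma_{\sigma^\circ}
\end{equation*}
from $\pt$ to $\pt$, which does not depend on $m$.
By Proposition~\ref{prop:action} we have $\kappa^{(m)} = \int_Z \nu^*\Delta_*(1)$, where $\Delta_*(1)$ is taken in $H(X \times X, L^m \boxtimes L^{-m})$.
By Example~\ref{ex:point}, it suffices to identify this number with the supertrace of $b_*a^*$.

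Let $e_i$ be a homogeneous basis of $H(X,L^m)$, and let $e_i^\vee$ be the basis of $H(X,L^{-m})$ with $\int_X e_i e_j^\vee = \delta_{ij}$.
We claim that
\begin{equation*}
\Delta_*(1) = \sum_i (-1)^{|e_i|}\, e_i \boxtimes e_i^\vee .
\end{equation*}
By Serre duality and the K\"unneth formula, this can be checked by pairing with the classes $e_j^\vee \boxtimes e_k$.
Using \eqref{eq:adjoint}, both sides give $(-1)^{|e_k|}\delta_{jk}$.
Applying \eqref{eq:adjoint} once more, we obtain
\begin{equation*}
\int_Z \nu^*\Delta_*(1)
= \sum_i (-1)^{|e_i|} \int_Z a^*(e_i)\, b^*(e_i^\vee)
= \sum_i (-1)^{|e_i|} \int_X b_*a^*(e_i)\, e_i^\vee
= \str(b_*a^*). \qedhere
\end{equation*}
\end{proof}

\begin{remark}
For $\gamma = \id$ the supertrace is $\sum_p (-1)^p \chi(X,\Omega^p_X \otimes L^m)$, which equals $\int_X c_n(X)$ for all $m$.
On the other hand, comparison with Lemma~\ref{lem:RR} shows that no marked correspondence acts as $\bp_X$ for all $m$ when $\int_X c_1(L)c_{n-1}(X) \neq 0$.
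\end{remark}

\section{Derived invariance}
\label{sec:proof}

In this section we prove Theorem~\ref{thm:main}.
In \S\ref{ss:marked-kernels} we turn an equivalence intertwining $L$ and $M$ into a marked correspondence which acts invertibly.
In \S\ref{ss:main-proof} we apply the trace formula to it.

\subsection{Marked kernels}
\label{ss:marked-kernels}

We first record the intertwining property at the level of kernels.

\begin{definition}
A \emph{marked kernel} from $(X,L)$ to $(Y,M)$ is an object $P \in \Db(X \times Y)$ together with an isomorphism $\theta \colon P \otimes L \to P \otimes M$ in $\Db(X \times Y)$.
If $P$ is a sheaf, we call $(P,\theta)$ a \emph{marked sheaf}.
\end{definition}

Let $(P',\theta')$ be a marked kernel from $(Y,M)$ to $(Z,N)$.
On $X \times Y \times Z$ we have isomorphisms
\begin{equation*}
\pr_{12}^*P \otimes \pr_{23}^*P' \otimes L \xrightarrow{\ \theta\ }
\pr_{12}^*P \otimes \pr_{23}^*P' \otimes M \xrightarrow{\ \theta'\ }
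\pr_{12}^*P \otimes \pr_{23}^*P' \otimes N .
\end{equation*}
Their composition pushes forward to a marking $\theta' * \theta$ of the convolution $P' * P$.

Let $\rho \colon T_{XY} \to X \times Y$ be the projection.
By \eqref{eq:T}, a marking of a coherent sheaf on $X \times Y$ is the same as a $\rho_*\cO_{T_{XY}}$-module structure.
So $\rho_*$ gives an exact equivalence from the category of coherent sheaves on $T_{XY}$ whose support is finite over $X \times Y$ to the category of marked sheaves.
Pulling back to $X^\circ \times Y^\circ$, we attach to a marked sheaf $(F,\theta)$ an equivariant coherent sheaf $F^\circ$ whose support is proper over $Y^\circ$.
The functor $(F,\theta) \mapsto F^\circ$ is exact.

The cohomology sheaves of a marked kernel are marked sheaves, so we may define
\begin{equation*}
v(P,\theta) = \sum_i (-1)^i\, v\big(\cH^i(P)^\circ\big) \in \Cor(X^\circ,Y^\circ).
\end{equation*}
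This is a marked correspondence, since the supports of the sheaves $\cH^i(P)^\circ$ are invariant.

\begin{lemma}
\label{lem:convolution}
For marked kernels as above, $v(P' * P, \theta' * \theta) = v(P',\theta') \circ v(P,\theta)$.
\end{lemma}

\begin{proof}
The truncation triangles $\tau_{\leq i-1}P \to \tau_{\leq i}P \to \cH^i(P)[-i]$ are functorial, so all of their morphisms are compatible with the markings induced by $\theta$.
The same holds after convolution with $(P',\theta')$.
The associated long exact sequences of cohomology sheaves are therefore exact sequences of marked sheaves.
Thus the left side of the formula is additive along the truncations of $P$, and likewise along those of $P'$.
The right side is additive by definition.
So we may assume that $P = \rho_*\cE$ and $P' = \rho_*\cE'$ for sheaves $\cE$ on $T_{XY}$ and $\cE'$ on $T_{YZ}$.

Let $T = (X^\circ \times Y^\circ \times Z^\circ)/\Gm$, with projections $q_{12}$, $q_{23}$, $q_{13}$ to $T_{XY}$, $T_{YZ}$, $T_{XZ}$.
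By flat base change, the convolution $P'^\circ * P^\circ$ is the pullback to $X^\circ \times Z^\circ$ of the complex
\begin{equation*}
\cE'' = q_{13*}(q_{12}^*\cE \otimes q_{23}^*\cE').
\end{equation*}
The scheme $T$ is the fiber product over $X \times Y \times Z$ of $T_{XY} \times Z$ and $X \times T_{YZ}$, both of which are flat and affine over it.
By the K\"unneth formula, the pushforward of $q_{12}^*\cE \otimes q_{23}^*\cE'$ to $X \times Y \times Z$ is $\pr_{12}^*P \otimes \pr_{23}^*P'$.
Hence $\rho_*\cE'' \cong P' * P$.
On $T$ the tautological isomorphism $L \cong N$ is the composition of the tautological isomorphisms $L \cong M$ and $M \cong N$, so the resulting marking of $P' * P$ is $\theta' * \theta$.
As $\rho$ is affine, we conclude that
\begin{equation*}
\cH^i(P' * P)^\circ \cong \cH^i(P'^\circ * P^\circ) \qquad \text{for all } i.
\end{equation*}
The formula now follows from Lemma~\ref{lem:mukai}.
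\end{proof}

\begin{proposition}
\label{prop:lift}
In the situation of Theorem~\textup{\ref{thm:main}}, there are marked correspondences $u$ from $(X,L)$ to $(Y,M)$ and $w$ from $(Y,M)$ to $(X,L)$ such that $u^{(m)}$ and $w^{(m)}$ are mutually inverse for all $m \geq 1$.
\end{proposition}

\begin{proof}
Let $P$ and $Q$ be the kernels of $\Phi$ and of its inverse, as in \S\ref{ss:kernels}.
The equivalences $\Phi(- \otimes L)$ and $\Phi(-) \otimes M$ have kernels $P \otimes L$ and $P \otimes M$.
By uniqueness of kernels, $P$ admits a marking $\theta$.
Dualizing $\theta$, we see that $Q$ admits a marking $\theta'$.

By \eqref{eq:inverse}, $\theta' * \theta$ is a marking of $\cO_{\Delta_X}$.
Such a marking is an automorphism of $L$, that is, a nonzero scalar.
The corresponding sheaf on $X^\circ \times X^\circ$ is the structure sheaf of the graph of an element of $\Gm$.
After rescaling $\theta'$, we may assume this element is $1$.
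Similarly, $\theta * \theta'$ corresponds to the graph of an element $g \in \Gm$ acting on $Y^\circ$.

Set $u = v(P,\theta)$ and $w = v(Q,\theta')$.
Lemmas~\ref{lem:convolution} and~\ref{lem:mukai} give $w \circ u = \id$ and $u \circ w = \Gamma_g$.
Thus $w^{(m)}u^{(m)} = \id$, while $u^{(m)}w^{(m)}$ is a nonzero scalar.
It follows that $u^{(m)}$ is bijective with inverse $w^{(m)}$.
\end{proof}

\subsection{Proof of the main theorem}
\label{ss:main-proof}

It remains to compare the operators $\bp_X$ and $\bp_Y$.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
Let $u$ and $w$ be as in Proposition~\ref{prop:lift}, and write $u = \sum_i u_i$ with $u_i$ of degree $i$.
Consider the marked correspondence
\begin{equation*}
\gamma = w \circ \sum_i i\, u_i
\end{equation*}
from $(X,L)$ to itself.
By \eqref{eq:commutator}, for every $m \geq 1$ we have
\begin{equation*}
\gamma^{(m)} = w^{(m)}\big(\bp_Y u^{(m)} - u^{(m)}\bp_X\big) = (u^{(m)})^{-1}\, \bp_Y\, u^{(m)} - \bp_X .
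\end{equation*}
Since $u^{(m)}$ is even, this gives
\begin{equation*}
\str\big(\gamma^{(m)}\big) = \str\big(\bp_Y \mid H(Y,M^m)\big) - \str\big(\bp_X \mid H(X,L^m)\big).
\end{equation*}
We evaluate the left side by Proposition~\ref{prop:trace} and the right side by Lemma~\ref{lem:RR}.
The result is an identity
\begin{equation}
\label{eq:final}
\sum_j a_j\lambda_j^m = A + Bm \qquad \text{for all } m \geq 1,
\end{equation}
where $A$ is a constant and
\begin{equation*}
B = \int_X c_1(L)\,c_{n-1}(X) - \int_Y c_1(M)\,c_{n-1}(Y).
\end{equation*}
Let $S$ be the shift operator on sequences, and apply $\prod_{\lambda_j \neq 1}(S - \lambda_j)$ to \eqref{eq:final}.
The left side becomes constant.
The right side becomes an affine function with slope $B\prod_{\lambda_j \neq 1}(1-\lambda_j)$.
Hence $B = 0$.
\end{proof}

\section{Applications}
\label{sec:applications}

In this section $X$ and $Y$ are derived equivalent smooth projective varieties of dimension $n \geq 1$.
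For a numerical invariant $e$ we write $\delta e = e(Y) - e(X)$.
We prove Theorem~\ref{thm:betti} in \S\ref{ss:betti}, and its corollaries in \S\ref{ss:low}.
Throughout we use that
\begin{equation}
\label{eq:columns}
\sum_{p-q=k} \delta h^{p,q} = 0 \qquad \text{for all } k,
\end{equation}
see \cite[Proposition~5.39]{Huybrechts}.

\subsection{Betti numbers}
\label{ss:betti}

The identity \eqref{eq:LW} converts Theorem~\ref{thm:main} into a statement about cohomology.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:betti}}]
The equality of Chern numbers is Theorem~\ref{thm:main} for $L = \omega_X$ and $M = \omega_Y$.
By \eqref{eq:columns} the Euler characteristics of $X$ and $Y$ agree.
So \eqref{eq:LW} shows that
\begin{equation}
\label{eq:moments}
\sum_{p,q} (-1)^{p+q}\Big(p - \frac n2\Big)^r \delta h^{p,q} = 0
\end{equation}
for $r = 0$ and $r = 2$.
For odd $r$ this holds by Serre duality.
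The equations \eqref{eq:moments} for $0 \leq r \leq 3$ say that $\delta\chi_y$ vanishes to order at least four at $y=-1$.

Next, observe that
\begin{equation*}
(p+q-n)^2 = 2\Big(p - \frac n2\Big)^2 + 2\Big(q - \frac n2\Big)^2 - (p-q)^2 .
\end{equation*}
Multiply by $(-1)^{p+q}\delta h^{p,q}$ and sum over $p$ and $q$.
The first two terms on the right contribute zero by \eqref{eq:moments} and Hodge symmetry, and the last contributes zero by \eqref{eq:columns}.
Therefore
\begin{equation}
\label{eq:betti}
\sum_i (-1)^i (i-n)^2\, \delta b_i = 0 .
\end{equation}
The analogous sum with exponent $0$ vanishes by \eqref{eq:columns}, and those with exponents $1$ and $3$ vanish by Poincar\'e duality.
Hence $P_Y - P_X$ vanishes to order at least four at $t=-1$.
\end{proof}

\subsection{Varieties of small dimension}
\label{ss:low}

We combine \eqref{eq:betti} with the equalities
\begin{equation}
\label{eq:forms}
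\delta h^{0,1} = 0 \qquad \text{and} \qquad \delta h^{0,2} = 0,
\end{equation}
proved in \cite{PS} and \cite[Theorem~1]{Abuaf-forms}, and with the invariance of signatures due to Antieau and Abuaf \cite{Abuaf-signature}.
We recall the proof of the latter in the form we need.

\begin{lemma}
\label{lem:signature}
If $k \equiv n \pmod 2$, then $\sum_{p-q=k} (-1)^p\, \delta h^{p,q} = 0$.
\end{lemma}

\begin{proof}
For $x \in H^j(X,\bC)$ set $x^\vee = (\sqrt{-1})^{j}x$.
The map on cohomology induced by an equivalence is real, preserves the subspaces $V_k = \bigoplus_{p-q=k}H^{p,q}$, and preserves the Mukai pairing $\int e^{c_1/2}x^\vee y$ \cite[Propositions~5.39 and~5.44]{Huybrechts}.
It commutes with multiplication by $\ch(\omega)$, and hence with multiplication by $c_1$.
So it preserves the form $\int x^\vee \bar y$ on $V_k$, which is Hermitian for $k \equiv n \pmod 2$.

Let $H^{a,b} \subset V_k$ be the summand with $a+b=n$.
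The other summands together form a hyperbolic space orthogonal to it.
By the Hodge--Riemann relations, the signature of the form is therefore, up to a sign depending only on $n$ and $k$,
\begin{equation*}
\sum_{j \geq 0} (-1)^j \big(h^{a-j,b-j} - h^{a-j-1,b-j-1}\big) = \sum_{j \in \bZ} (-1)^j h^{a+j,b+j}. \qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:six}}]
By the symmetries of the Hodge diamond it is enough to consider $p \leq q$ and $p+q \leq 6$.
For $q-p \in \{2,4,5,6\}$, the relations \eqref{eq:columns}, \eqref{eq:forms}, and Lemma~\ref{lem:signature} give $\delta h^{p,q} = 0$.
For the remaining values of $q-p$ they give
\begin{equation*}
\delta h^{2,2} = 0, \qquad
\delta h^{3,3} = -2\,\delta h^{1,1}, \qquad
\delta h^{2,3} = -\delta h^{1,2}, \qquad
\delta h^{1,4} = -\delta h^{0,3}.
\end{equation*}
In terms of Betti numbers, we obtain
\begin{equation*}
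\delta b_1 = \delta b_4 = 0, \qquad \delta b_2 = \delta h^{1,1}, \qquad \delta b_5 = -\delta b_3, \qquad \delta b_6 = -2\,\delta b_2 .
\end{equation*}
Now \eqref{eq:betti} reads $16\,\delta b_2 - 9\,\delta b_3 - \delta b_5 = 0$, that is, $\delta b_3 = 2\,\delta b_2$.
This proves (1) and (2).
It also shows that
\begin{equation*}
\delta h^{1,1} = \delta h^{1,2} + \delta h^{0,3},
\end{equation*}
which proves the first claim of (3).
Finally, if $X$ has no odd rational cohomology, then by \eqref{eq:columns} neither does $Y$.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:eight}}]
By \eqref{eq:columns} we also have $h^{p,q}(Y) = 0$ for $p \neq q$.
So for both varieties the Hodge numbers are determined by the even Betti numbers, and the Picard number is $b_2$.
Assume $\delta b_2 = 0$.
If $n=7$, then \eqref{eq:columns} and \eqref{eq:betti} give $\delta b_4 + \delta b_6 = 0$ and $9\,\delta b_4 + \delta b_6 = 0$, so both differences vanish.
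If $n=8$, then \eqref{eq:columns} and Lemma~\ref{lem:signature} give $\delta b_6 = 0$ and $2\,\delta b_4 + \delta b_8 = 0$, and \eqref{eq:betti} gives $\delta b_4 = 0$.
The converse is clear.
\end{proof}

\end{document}
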